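\documentclass[11pt]{article}

\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\Symm}{\mathbb R^{d\times d}_{\mathrm{sym}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
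\newcommand{\eps}{\varepsilon}
\newcommand{\rmd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\oP}{o_{\Prob}(1)}
\newcommand{\OP}{O_{\Prob}(1)}

\title{Spectral Message Passing and the Algorithmic Threshold\\ of Random Matrix Discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cA x=n^{-1/2}\sum_{i\le n}x_iA_i$, where the $A_i$ are independent $d\times d$ GOE matrices and $2n/d^2\to\alpha$. For every $\alpha>0$ we determine the smallest value of $\|\cA x\|_{\op}$ that a noise-stable algorithm can reach with $x\in\{-1,+1\}^n$. It is the value $\kappa_*(\alpha)$ of a variational problem coupling a binary martingale to a free Brownian motion. A linear-time message passing algorithm with noncommutative polynomial nonlinearities attains $\kappa_*(\alpha)+\eps$, and every noise-stable algorithm fails with high probability at $\kappa_*(\alpha)-\eps$. At every $\alpha$ the threshold lies strictly below the bound of Chen and El Alaoui, even when their control is optimized. As $\alpha\to0$ we show that $2-\kappa_*(\alpha)\asymp(\alpha\log(1/\alpha))^{2/5}$. The earlier algorithm gains order $\alpha^{1/2}$, and we prove that the best signing gains order $\alpha^{1/3}$.
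\end{abstract}

\tableofcontents

\section{Introduction}
We study iterative algorithms acting on the random linear map
\[
\cA:\R^n\to\Symm\,,\qquad \cA x=\frac1{\sqrt n}\sum_{i=1}^nx_iA_i\,.
\]
Here $A_1,\dots,A_n$ are independent GOE matrices, with variance $1/d$ off the diagonal and $2/d$ on it. Throughout, $d\to\infty$ and $\alpha_d=2n/d^2\to\alpha\in(0,\infty)$. A sign vector chosen without looking at the matrices has $\|\cA x\|_{\op}\to2$, and the random matrix discrepancy problem~\cite{KZ} asks how far below $2$ one can go.

Chen and El Alaoui~\cite{CE} approached this problem through an Approximate Message Passing (AMP) iteration whose matrix messages are linear, so that its output is always semicircular. They proposed using spectral nonlinearities, and asked for the best norm attainable by Lipschitz algorithms. We carry out this proposal. In Section~\ref{sec:application} we find the exact threshold, at every $\alpha$, for the class of all noise-stable algorithms.

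We equip $\R^n$ and $\Symm$ with the inner products
\[
\ip x{x'}=\frac1n\sum_{i}x_ix_i'\,,\qquad \ip M{M'}=\tau_d(MM')\,,\qquad\tau_d=\frac1d\Tr\,,
\]
and write $\|\cdot\|_2$ for both norms. Adjoints, projections and the norms $\|\cdot\|_{2\to2}$, $\|\cdot\|_{\HS}$ of linear maps refer to these inner products. In orthonormal bases, the entries of $\cA$ are independent $N(0,2/d^2)$, so $\|\cA\|_{2\to2}$ is bounded by a constant with high probability. In the same bases a GOE matrix has covariance $(2/d^2)I$, and a standard Gaussian vector in $\R^n$ has covariance $n^{-1}I$.

The iteration is specified by an integer $N$ and, for $1\le k\le N$, by
\begin{itemize}[nosep]
\item a function $v_k:\R^k\to\R$, applied entrywise;
\item a self-adjoint polynomial $e_k$ with real coefficients in $k-1$ noncommuting variables;
\item a vector $f_k\in\R^N$.
\end{itemize}
It also uses a random seed. We append $N$ independent Gaussian rows to $\cA$, obtaining a map $\bar\cA:\R^n\to\Symm\oplus\R^N$ with independent $N(0,2/d^2)$ entries. We draw independent standard Gaussian vectors $\tilde z^k\in\R^n$, and independent centered Gaussians $\tilde W^k\in\Symm\oplus\R^N$ of covariance $(2/d^2)I$. For $k=1,\dots,N$, set
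\begin{align}
\hat e_k&=\mathrm{GS}\big(e_k(W^1,\dots,W^{k-1})\oplus f_k\big)\,,&
z^k&=\alpha_d^{-1/2}P_{k-1}^\perp\bar\cA^*\hat e_k+P_{k-1}\tilde z^k\,,\label{eq:AMP0}\\
\hat v_k&=\mathrm{GS}\big(v_k(z^1,\dots,z^k)\big)\,,&
\bar W^k&=Q_k^\perp\bar\cA\hat v_k+Q_k\tilde W^k\,.\label{eq:AMP1}
\end{align}
Here $W^k$ is the matrix component of $\bar W^k$. The symbol $\mathrm{GS}$ denotes Gram--Schmidt orthonormalization against the earlier vectors in the same space; in case of linear dependence we take any new orthonormal vector. Finally, $P_k$ and $Q_k$ project onto the spans of $\hat v_1,\dots,\hat v_k$ and of $\hat e_1,\dots,\hat e_k$. These projections play the role of the Onsager corrections.

\section{Limiting state evolution}\label{sec:SE}
We first fix the free probability setting. For a real Hilbert space $\mathfrak h$, the semicircular system $(s(h))_{h\in\mathfrak h}$ generates a von Neumann algebra with trace $\tau$ and operator norm $\|\cdot\|$. Its $L^2$ space, with norm $\|\cdot\|_2$, is the full Fock space $\bigoplus_{j\ge0}\mathfrak h_{\mathbb C}^{\otimes j}$. Let $\cH(\mathfrak h)$ be the real Hilbert space obtained by closing the self-adjoint polynomials with real coefficients, and put $\|Y\|=\infty$ if $Y$ is unbounded. We use three standard facts~\cite{BKS,BS}.
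\begin{enumerate}[label=(F\arabic*)]
\item A contraction $T:\mathfrak h\to\mathfrak h'$ induces a trace-preserving map $\Gamma(T):\cH(\mathfrak h)\to\cH(\mathfrak h')$, acting as $T^{\otimes j}$ in degree $j$. It contracts both $\|\cdot\|$ and $\|\cdot\|_2$. If $T$ is an orthogonal projection, $\Gamma(T)$ is a conditional expectation.
\item An element $Y$ of degree $j$ satisfies $\|Y\|\le(j+1)\|Y\|_2$.
\item If $h$ is a unit vector and $U_j$ is the monic Chebyshev polynomial of the second kind on $[-2,2]$, then $U_j(s(h))$ is the tensor $h^{\otimes j}$.
\end{enumerate}
For $\mathfrak h=\R^N$ we write $\cH_N$ for the space, $s_1,\dots,s_N$ for the standard free semicirculars, and $\pi_k$ for the conditional expectation given $s_1,\dots,s_k$. For $\mathfrak h=L^2[0,1]$ we write $\cH$ for the space, $S_q=s(\one_{[0,q]})$ for the free Brownian motion, and $\Pi_q$ for the conditional expectation given $(S_r)_{r\le q}$. Thus $\Pi_0=\tau$, and $\Pi_q$ is the identity for $q\ge1$.

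\begin{assumption}[Vector nonlinearities]\label{ass:v}
The $v_k$ are bounded and Borel. For independent standard Gaussians $Z_1,\dots,Z_N$, the variables $v_k(Z)=v_k(Z_1,\dots,Z_k)$ are orthonormal.
\end{assumption}

\begin{assumption}[Matrix nonlinearities]\label{ass:e}
The Gram matrix $\Sigma$ of the elements $e_k(s)=e_k(s_1,\dots,s_{k-1})$ of $\cH_N$ satisfies $\Sigma\preceq I$, and $f_1,\dots,f_N$ have Gram matrix $I-\Sigma$.
\end{assumption}

\begin{definition}[Stability]\label{def:stable}
Let $\cA^{(\lambda)}=\lambda\cA+\sqrt{1-\lambda^2}\,\tilde\cA$, with $\tilde\cA$ an independent copy of $\cA$. A sequence of measurable maps $x=x_d(\cA,\omega)$, where $\omega$ is an independent seed, is \emph{stable} if for every $\eta>0$,
\[
\lim_{\lambda\uparrow1}\limsup_{d\to\infty}\Prob\big(\|x(\cA,\omega)-x(\cA^{(\lambda)},\omega)\|_2>\eta\big)=0\,.
\]
A \emph{stable algorithm} is such a sequence with values in $\{-1,+1\}^n$.
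\end{definition}

\begin{theorem}\label{thm:SE}
Under Assumptions~\ref{ass:v} and~\ref{ass:e}, the iteration \eqref{eq:AMP0}--\eqref{eq:AMP1} has the following properties.
\begin{enumerate}[label=(\roman*)]
\item The $z^k$ are standard Gaussian vectors, the $W^k$ are GOE matrices, and all are independent.
\item For every $k$,
\[
\Big\|\cA\,v_k(z)-W^k-\sqrt\alpha\sum_{j\le k}\E[Z_jv_k(Z)]\,e_j(W)\Big\|_{\op}=\oP\,.
\]
\item Each vector $v_k(z)$ is stable.
\end{enumerate}
\end{theorem}

For independent GOE matrices, the normalized trace and the operator norm of any fixed polynomial converge to those of the same polynomial in free semicirculars~\cite{Voi,Sch}. Hence Theorem~\ref{thm:SE} gives the joint strong convergence
\begin{equation}\label{eq:strong}
\big(\cA\,v_k(z)\big)_{k\le N}\longrightarrow\Big(s_k+\sqrt\alpha\sum_{j\le k}\E[Z_jv_k(Z)]\,e_j(s)\Big)_{k\le N}\,.
\end{equation}
Strong convergence for AMP was introduced in~\cite{CE}, for linear matrix messages. Nonlinear spectral maps are covered by~\cite{BMN}, see also~\cite{NLS}, but those results concern averaged observables and do not exclude outlying eigenvalues. The proof of Theorem~\ref{thm:SE} uses Bolthausen's conditioning~\cite{Bol}. Filling in the explored directions with fresh noise, as in the analysis of~\cite{LW}, makes the iterates exactly Gaussian. For this reason $v_k$ may be discontinuous, and no separate rounding step is needed.

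\section{Application to random matrix discrepancy}\label{sec:application}
The random problem was introduced by Kunisky and Zhang~\cite{KZ}. Maillard~\cite{Mai} proved that for a GOE matrix $W$ and $0<\kappa<2$,
\begin{equation}\label{eq:LDP}
-\frac1{d^2}\log\Prob(\|W\|_{\op}\le\kappa)\longrightarrow
\Lambda(\kappa):=-\frac{\kappa^4}{128}+\frac{\kappa^2}8-\frac12\log\frac\kappa2-\frac38\,.
\end{equation}
So with high probability no signing has norm at most $\kappa$ when $\alpha<2\Lambda(\kappa)/\log2$. He also showed that such signings exist above a second threshold, which does not tend to zero as $\kappa\uparrow2$.

To state the algorithmic results, let $B$ be a Brownian motion with filtration $(\mathcal F_t)$. A \emph{control} is a square-integrable predictable process $(b_t)_{t\le T}$ such that $G_t=\int_0^tb_s\,\rmd B_s$ satisfies $G_T\in\{-1,+1\}$ almost surely. The horizon $T$ is arbitrary.

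\begin{theorem}[\cite{CE}]\label{thm:CE}
For every nonnegative control $b$ and $\eps>0$, an efficient algorithm finds with high probability a signing of norm at most $2\sqrt{J_\alpha(b)}+\eps$, where
\[
J_\alpha(b)=\int_0^T\Big(\sqrt{\E b_t^2}-\sqrt\alpha\,\E b_t\Big)^2\rmd t\,.
\]
As $\alpha\to\infty$ there are such controls with $J_\alpha(b)=O(1/(\alpha\log\alpha))$.
\end{theorem}

K{\i}z{\i}lda\u{g} and Li~\cite{KL} independently reached the order $(\alpha\log\alpha)^{-1/2}$ for large $\alpha$. They proved that it is optimal up to a constant factor for a class of noise-stable algorithms, and pointed to the threshold at a fixed margin as a further question. Stojnic~\cite{Sto} suggested, from a proxy model and simulations, that the computational gap is small or absent for small $\alpha$. In the vector version of the problem, Huang, Sellke and Sun~\cite{HSS} characterized the reach of Lipschitz algorithms by a stochastic control problem; see also~\cite{AS,MZ}.

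\paragraph{Our results.}
To a control $b$ we attach a clock and a remaining budget:
\[
q_b(t)=\int_0^t\E b_s^2\,\rmd s\,,\qquad \rho_b(t)=\int_t^T(\E b_s)^2\,\rmd s\,.
\]
The clock increases continuously from $0$ to $1$. An element $Y\in\cH$ is an \emph{admissible correction} for $b$ if
\begin{equation}\label{eq:admissible}
\tau(Y)=0\,,\qquad \big\|Y-\Pi_{q_b(t)}Y\big\|_2^2\le\alpha\,\rho_b(t)\quad\text{for all }t\in[0,T]\,.
\end{equation}
Define
\begin{equation}\label{eq:kappa}
\kappa_*(\alpha)=\inf\big\{\|S_1+Y\|\;:\;b\text{ a control},\ Y\text{ admissible for }b\big\}\,.
\end{equation}

\begin{theorem}\label{thm:main}
The following holds for every $\alpha\in(0,\infty)$ and $\eps>0$.
\begin{enumerate}[label=(\roman*)]
\item There is a stable algorithm $x$ with
\[
\Prob\big(\|\cA x\|_{\op}\le\kappa_*(\alpha)+\eps\big)\longrightarrow1\,.
\]
It makes $O_{\alpha,\eps}(1)$ calls to $\cA$ and $\cA^*$, and uses $O_{\alpha,\eps}(nd^2)$ arithmetic operations.
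\item Every stable algorithm $x$, whatever its running time, satisfies
\[
\Prob\big(\|\cA x\|_{\op}\le\kappa_*(\alpha)-\eps\big)\longrightarrow0\,.
\]
\end{enumerate}
\end{theorem}

Part (ii) assumes neither a Lipschitz bound nor concentration of overlaps, and it requires no rate in Definition~\ref{def:stable}. It applies to any signing that can be approximated arbitrarily well in $\|\cdot\|_2$ by Lipschitz algorithms. It also applies whenever each $x_i$ is the sign of a polynomial of bounded degree in $\cA$, since such functions have uniformly small noise sensitivity~\cite{Kan}.

Theorem~\ref{thm:CE} corresponds to a linear correction, namely
\begin{equation}\label{eq:linear}
Y=-\sqrt\alpha\int_0^T\frac{\E b_t}{\sqrt{\E b_t^2}}\,\rmd S_{q_b(t)}\,,\qquad 0/0:=0\,.
\end{equation}
This $Y$ satisfies~\eqref{eq:admissible} with equality, and $S_1+Y$ is semicircular with variance $J_\alpha(b)$. Since $\|Y\|_2\le\sqrt\alpha$, every control has $2\sqrt{J_\alpha(b)}\ge2-2\sqrt\alpha$. The next theorem shows that the choice~\eqref{eq:linear} is never optimal, and that it misses the correct order for small $\alpha$.

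\begin{theorem}\label{thm:estimates}
\begin{enumerate}[label=(\roman*)]
\item For every $\alpha>0$, we have $0<\kappa_*(\alpha)<\inf_b2\sqrt{J_\alpha(b)}$.
\item As $\alpha\to0$, we have $2-\kappa_*(\alpha)\asymp\big(\alpha\log(1/\alpha)\big)^{2/5}$.
\item As $\alpha\to\infty$, we have $\kappa_*(\alpha)\asymp(\alpha\log\alpha)^{-1/2}$.
\end{enumerate}
\end{theorem}

Part (iii) recovers the order found in~\cite{CE,KL}. To interpret part (ii), we locate the satisfiability threshold up to a constant factor, uniformly in the margin.

\begin{theorem}\label{thm:existence}
If $0<\kappa<2$ and $\alpha>64\Lambda(\kappa)$, then with high probability some signing has $\|\cA x\|_{\op}\le\kappa$.
\end{theorem}

Since $\Lambda(2-\delta)\sim\delta^3/12$, Theorem~\ref{thm:existence} and Maillard's first moment bound show that $2-\min_x\|\cA x\|_{\op}$ has order $\alpha^{1/3}$ for small $\alpha$. Stable algorithms therefore miss the optimum at all sufficiently small $\alpha$, and they do so with a different exponent.

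\subsection{Informal description of the threshold}
As in incremental AMP~\cite{Sub,Mon,AMS,CE}, each coordinate of the signing follows the martingale $G$. The Gaussian parts $W^k$ of the successive increments of $\cA x$ add up to $S_1$. By~\eqref{eq:strong}, step $k$ also contributes $\sqrt\alpha\,\ell_ke_k$, where $\ell_k$ is the covariance of the step with its driving noise. The polynomial $e_k$ may depend on all matrices seen so far, but not on later ones. So the part of the correction that is still unknown at time $t$ must be produced by the steps after $t$, whose total budget is $\alpha\rho_b(t)$. This is the constraint~\eqref{eq:admissible}. Unlike the budget in~\cite{HSS}, it is integrated from the terminal time and is not imposed pointwise.

For the converse we reveal $\cA$ in $N$ independent pieces and follow the conditional mean of the output. This idea comes from the branching overlap gap method~\cite{HS,HSS}. Stability makes the increments small, and after conditioning on a few extra bits they are also spread over many directions. Gordon's inequality can then be applied at each step. It gives one linear inequality for each noncommutative polynomial, and convex duality turns these inequalities into an admissible correction.

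\subsection{Discretizing controls and corrections}
Let $\varphi$ and $\Phi$ be the standard Gaussian density and distribution function. The \emph{width} of a pair $(\xi,\xi')$ of bounded random variables is the supremum of $\E[Z(\xi'-\xi)]$ over all couplings with a standard Gaussian $Z$ independent of $\xi$. By the rearrangement inequality, it is attained when $\xi'$ is the $\Phi(Z)$-quantile of its conditional law given $\xi$.

Let $(\xi_k)_{0\le k\le N}$ be a bounded martingale whose steps have widths $\ell_k$. Apply this coupling at each step, with independent standard Gaussians $Z_k$ independent of $\xi_0$. We obtain a Markov martingale, the \emph{quantile chain}, whose consecutive pairs have the original laws. In it, $\xi_k$ is a function of $(\xi_{k-1},Z_k)$, and $\E[Z_k\xi_k]=\ell_k$.

\begin{lemma}\label{lem:shift}
For $Y\in\cH$ and $0<\eps<1$ there is $Y^\eps\in\cH$ with $\tau(Y^\eps)=\tau(Y)$,
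\[
\|S_1+Y^\eps\|\le\|S_1+Y\|+2\sqrt\eps\,,\qquad
\|Y^\eps-\Pi_qY^\eps\|_2\le\|Y-\Pi_{q+\eps}Y\|_2\quad\text{for all }q\ge0\,.
\]
\end{lemma}
\begin{proof}
Let $Th=h(\cdot+\eps)$, extended by zero, and $Y^\eps=\Gamma(T)Y$. Then $\Gamma(T)S_1=S_{1-\eps}$ and $\Pi_q\Gamma(T)=\Gamma(T)\Pi_{q+\eps}$. The claims follow from (F1) and $\|S_1-S_{1-\eps}\|=2\sqrt\eps$.
\end{proof}

The next lemma is a finite version of Lance's interpolation theorem for nest algebras~\cite{Lan}.

\begin{lemma}\label{lem:nest}
Let $Y_1,\dots,Y_N$ be orthogonal vectors in a real Hilbert space, and let $\lambda_k\ge0$ satisfy $\sum_{j\ge k}\|Y_j\|_2^2\le\sum_{j\ge k}\lambda_j^2$ for all $k$. Then $\sum_kY_k=\sum_k\lambda_ke_k$ for some vectors $e_k\in\operatorname{span}(Y_1,\dots,Y_k)$ whose Gram matrix is at most $I$.
\end{lemma}
\begin{proof}
Starting from the origin, lay consecutive intervals $I_N,\dots,I_1$ with $|I_j|=\|Y_j\|_2^2$. Starting again from the origin, lay $I'_N,\dots,I'_1$ with $|I'_j|=\lambda_j^2$. By hypothesis $I_j\subset\bigcup_{k\ge j}I'_k$. The map $Uh=\sum_jY_j|I_j|^{-1}\int_{I_j}h$, with null intervals omitted, is a contraction on $L^2(\R_+)$. Take $e_k=U(\one_{I'_k}/\lambda_k)$, or $e_k=0$ if $\lambda_k=0$.
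\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(i)}
Choose $b$ and an admissible $Y$ with $\|S_1+Y\|<\kappa_*(\alpha)+\eps/4$, and choose $N\ge2$ with $2/\sqrt N<\eps/4$. Take $0=t_0<\dots<t_N=T$ with $q_b(t_k)=k/N$, and let $\ell_k$ be the width of $(G_{t_{k-1}},G_{t_k})$. Testing with $Z$ proportional to $\int_{t_{k-1}}^{t_k}\E b_s\,\rmd B_s$ gives $\ell_k^2\ge\rho_b(t_{k-1})-\rho_b(t_k)$. The quantile chain of $(G_{t_k})$ ends at $F(Z_1,\dots,Z_N)$, for a Borel function $F:\R^N\to\{-1,+1\}$. Its increments have variance $1/N$, and $\E[Z_kF]=\ell_k$.

Identify $s_k$ with $\sqrt N(S_{k/N}-S_{(k-1)/N})$. Apply Lemma~\ref{lem:shift} with parameter $1/N$, and then take the conditional expectation given $s_1,\dots,s_N$. This yields $Y'\in\cH_N$ with $\|S_1+Y'\|<\kappa_*(\alpha)+\eps/2$ and
\begin{equation}\label{eq:strict}
\tau(Y')=0\,,\qquad\|Y'-\pi_{k-1}Y'\|_2^2\le\alpha\rho_b(t_k)\le\alpha\sum_{j>k}\ell_j^2\,,\qquad1\le k\le N\,.
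\end{equation}

We next make $Y'$ a polynomial. For $\lambda<1$, (F1) gives $\|S_1+\Gamma(\lambda I)Y'\|\le\|S_1+Y'\|+2(1-\lambda)$. By (F2), the expansion of $\Gamma(\lambda I)Y'$ by degree converges in operator norm. Both $\Gamma(\lambda I)$ and truncation in degree are $L^2$ contractions commuting with every $\pi_k$. We may thus assume that $Y'$ is a polynomial satisfying~\eqref{eq:strict} and $\|S_1+Y'\|<\kappa_*(\alpha)+3\eps/4$.

By~\eqref{eq:strict}, we have $Y'=\sum_{k\le N}Y_k$ with $Y_1=0$ and $Y_k=(\pi_{k-1}-\pi_{k-2})Y'$ for $k\ge2$. Moreover Lemma~\ref{lem:nest} applies with $\lambda_k=\sqrt\alpha\,\ell_k$. So $Y'=\sqrt\alpha\sum_k\ell_ke_k(s)$, for polynomials $e_k$ that satisfy Assumption~\ref{ass:e} with suitable $f_k$.

Approximate $F$ in $L^2$ by a function $\tilde F$ with values $\pm1$ that is constant on the cells of a finite rectangular grid. Write $\tilde F=\sum_k\sigma_kv_k$, where $\sigma_k\ge0$, the $v_k$ have unit norm, and $\sum_{j\le k}\sigma_jv_j=\E[\tilde F\mid Z_1,\dots,Z_k]$ for $k\ge1$. If the approximation is close, then $\sigma_k$ is close to $N^{-1/2}$, and the $v_k$ are step functions satisfying Assumption~\ref{ass:v}.

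Run \eqref{eq:AMP0}--\eqref{eq:AMP1} and output $x=\tilde F(z^1,\dots,z^N)$. By Theorem~\ref{thm:SE} and~\eqref{eq:strong}, $x$ is stable and
\[
\|\cA x\|_{\op}\xrightarrow{\ \Prob\ }\Big\|\sum_k\sigma_ks_k+\sqrt\alpha\sum_k\E[Z_k\tilde F]\,e_k(s)\Big\|\,.
\]
As $\tilde F\to F$ with the $e_k$ held fixed, the right side tends to $\|S_1+Y'\|$. It is therefore below $\kappa_*(\alpha)+\eps$ for a suitable $\tilde F$. The algorithm uses $2N$ calls to $\cA$ and $\cA^*$, a bounded number of matrix products, and $O(n)$ further operations. \qed

\subsection{Two implementations and the proof of Theorem~\ref{thm:estimates}}
We first determine how much budget can remain when the clock reads $1-u$. Below, $c$ and $C$ denote positive universal constants.

\begin{lemma}\label{lem:budget}
\begin{enumerate}[label=(\roman*)]
\item Every admissible correction satisfies $\|Y-\Pi_{1-u}Y\|_2\le u\sqrt{2\alpha\log(4/u)}$ for $0<u\le1$.
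\item Given a control $b$ on $[0,T]$ and $0<u\le1/2$, there is a control $b'$ on $[0,T+1]$ such that, for $t\le T$,
\[
q_{b'}(t)=(1-u)q_b(t)\,,\qquad\rho_{b'}(t)\ge(1-u)\rho_b(t)+cu^2\log(1/u)\,.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Choose $t$ with $q_b(t)=1-u$. We may assume $\rho_b(t)>0$. The variable $Z=\rho_b(t)^{-1/2}\int_t^T\E b_s\,\rmd B_s$ is a standard Gaussian independent of $\mathcal F_t$. The event $D=\{G_T\ne\sign G_t\}$, with $\sign0=1$, has probability $\E(1-|G_t|)/2\le u/2$. Therefore
\[
\sqrt{\rho_b(t)}=\E[(G_T-\sign G_t)Z]\le2\E[|Z|\one_D]\le2\Prob(D)\sqrt{2\log(2/\Prob(D))}\le u\sqrt{2\log(4/u)}\,.
\]
The middle bound is Jensen's inequality applied to $e^{\lambda|Z|}$ given $D$, optimized over $\lambda$.

(ii) Put $b'=\sqrt{1-u}\,b$ on $[0,T]$, and $\beta=(1-\sqrt{1-u})/2\in[u/4,1/4]$. Let $G'_{T+1}=-G_T$ if $G_T(B_{T+1}-B_T)<\Phi^{-1}(\beta)$, and $G'_{T+1}=G_T$ otherwise. Then $\E[G'_{T+1}\mid\mathcal F_T]=\sqrt{1-u}\,G_T$, so martingale representation defines $b'$ on $[T,T+1]$. We have
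\[
\int_T^{T+1}\E b'_s\,\rmd s=\E[G'_{T+1}(B_{T+1}-B_T)]=2\varphi(\Phi^{-1}(\beta))\ge c\beta\sqrt{\log(1/\beta)}\,,
\]
and Cauchy--Schwarz completes the proof.
\end{proof}

We also need one direction of Lehner's norm formula~\cite{Leh}.

\begin{lemma}\label{lem:edge}
Let $X=\Pi_{1-u}X\in\cH$ have a symmetric distribution, and let $z>\|X\|$. Then
\[
\|X+S_1-S_{1-u}\|\le z+u\,\tau\big((z-X)^{-1}\big)\,.
\]
\end{lemma}
\begin{proof}
Write $S_1-S_{1-u}=L+L^*$, where $L$ is the creation operator of $\one_{[1-u,1]}$, and put $V=z-X$. Then $L^*V^{-1}L=u\,\tau(V^{-1})$, so
\[
0\le(V^{1/2}-V^{-1/2}L)^*(V^{1/2}-V^{-1/2}L)=z+u\,\tau(V^{-1})-(X+L+L^*)\,.
\]
The same argument applies to $-X$ and $-L$.
\end{proof}

Both implementations spend the budget of Lemma~\ref{lem:budget}(ii) on truncating the spectrum at time $1-u$. Write $\clip_a(t)=\max(-a,\min(t,a))$. A correction with $Y=\Pi_{1-u}Y$ satisfies the inequality in~\eqref{eq:admissible} for $b'$ automatically when $t\ge T$.

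\paragraph{First implementation: small $\alpha$.}
Let $q=1-u$ with $u$ small, $a=2\sqrt q-u^2$, $X=\clip_a(S_q)$ and $Y=X-S_q$. The semicircle law gives mass of order $u^3$ to $[a,2\sqrt q]$, so $\|Y\|_2^2\le Cu^7$. By Lemma~\ref{lem:budget}(ii), $Y$ is admissible for some control as soon as $Cu^7\le c\alpha u^2\log(1/u)$. For small $\alpha$ this allows $u$ of order $(\alpha\log(1/\alpha))^{1/5}$.

Take $z=1+q$. Then $\tau((z-S_q)^{-1})=1$ and $z-a\le2u^2$. For $t\in[a,2\sqrt q]$,
\[
\frac1{z-t}-\frac1{z-a}\ge\frac{t-a}{4u^4}\,.
\]
Truncating the upper edge therefore lowers the trace of the resolvent by at least $cu$. Truncating the lower edge raises it by $O(u^5)$. Lemma~\ref{lem:edge} gives, for small $u$,
\begin{equation}\label{eq:small-upper}
\kappa_*(\alpha)\le\|S_1+Y\|\le1+q+u(1-cu)=2-cu^2\le2-c'\big(\alpha\log(1/\alpha)\big)^{2/5}\,.
\end{equation}

\paragraph{Second implementation: improving any linear correction.}
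Fix $\alpha$ and let $J_*=\inf_bJ_\alpha(b)$. By Lemma~\ref{lem:budget}(i), every admissible $Y$ satisfies
\begin{equation}\label{eq:large-lower}
\|S_1+Y\|\ge\|(I-\Pi_{1-u})(S_1+Y)\|_2\ge\sqrt u-u\sqrt{2\alpha\log(4/u)}\,.
\end{equation}
Hence $\kappa_*(\alpha)>0$. Since $\kappa_*(\alpha)\le2\sqrt{J_*}$ by~\eqref{eq:linear}, also $J_*>0$. In the rest of this paragraph, implicit constants depend on $\alpha$ only.

For small $u$, choose $b$ with $J_\alpha(b)\le J_*+u$, and let $b'$ be given by Lemma~\ref{lem:budget}(ii). Let $Y_1$ be the integral~\eqref{eq:linear} with the clock $(1-u)q_b$ in place of $q_b$. Then $X_0=S_{1-u}+(1-u)Y_1$ is semicircular, with standard deviation $\sigma=\sqrt{J_*}+O(u)$. Set
\[
\delta=u^{6/7}\,,\qquad X=\clip_{2\sigma-\delta}(X_0)\,,\qquad Y=X-S_{1-u}=(1-u)Y_1+(X-X_0)\,.
\]
We have $\|X-X_0\|_2^2=O(\delta^{7/2})=O(u^3)$. By convexity of $\|\cdot\|_2^2$, for $t\le T$,
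\[
\|Y-\Pi_{q_{b'}(t)}Y\|_2^2\le(1-u)^2\alpha\rho_b(t)+u^{-1}\|X-X_0\|_2^2\le(1-u)\alpha\rho_b(t)+O(u^2)\,.
\]
So $Y$ is admissible for $b'$ when $u$ is small. With $z=2\sigma-\delta/2$ we have $z-X\ge(2\sigma-X_0)/2$, and hence $\tau((z-X)^{-1})\le2/\sigma$. By Lemma~\ref{lem:edge},
\begin{equation}\label{eq:strict-gain}
\kappa_*(\alpha)\le2\sigma-\frac\delta2+\frac{2u}\sigma=2\sqrt{J_*}-\frac12u^{6/7}+O(u)\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:estimates}]
Part (i) follows from~\eqref{eq:large-lower} and~\eqref{eq:strict-gain} with $u$ small. For (iii), take $u=1/(16\alpha\log\alpha)$ in~\eqref{eq:large-lower}, and use Theorem~\ref{thm:CE} for the upper bound. One half of (ii) is~\eqref{eq:small-upper}.

For the other half, suppose $Y$ is admissible and $\|S_1+Y\|\le2-\delta$, with $0<\delta\le1$. Let $y$ be the spectral projection of $S_1$ on $[2-\delta/2,2]$, divided by its trace. Then $y\ge0$, $\tau(y)=1$ and $\|y\|_2\le C\delta^{-3/4}$. Since $\tau(yS_1)\ge2-\delta/2$ and $\tau(y(S_1+Y))\le2-\delta$, we have $|\tau(yY)|\ge\delta/2$.

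Expand $y=\sum_ja_jU_j(S_1)$. As $|U_j|\le j+1$ on $[-2,2]$, we have $|a_j|\le j+1$. By (F3),
\[
\|\Pi_{1-u}y\|_2^2=\sum_ja_j^2(1-u)^j\le2u^{-3}\,.
\]
Let $u_i=2^{-i}$, and let $m$ be the largest index with $u_m\ge\sqrt\delta$. Using $\tau(Y)=0$ and Lemma~\ref{lem:budget}(i),
\begin{align*}
|\tau(yY)|&\le\sum_{i<m}\|\Pi_{1-u_{i+1}}y\|_2\,\|Y-\Pi_{1-u_i}Y\|_2+\|y\|_2\,\|Y-\Pi_{1-u_m}Y\|_2\\
&\le C\sqrt{\alpha\log(4/\delta)}\Big(\sum_{i<m}u_i^{-1/2}+\delta^{-3/4}u_m\Big)\le C\delta^{-1/4}\sqrt{\alpha\log(4/\delta)}\,.
\end{align*}
Thus $\delta^{5/2}\le C\alpha\log(4/\delta)$. For small $\alpha$ this gives $\delta\le C(\alpha\log(1/\alpha))^{2/5}$.
\end{proof}

\subsection{Discussion}
\paragraph{Evaluating the threshold.} For a fixed control, \eqref{eq:kappa} is a convex problem. We do not have a closed form for its value, nor the leading constants in Theorem~\ref{thm:estimates}(ii)--(iii).

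\paragraph{Beyond stable algorithms.} Theorem~\ref{thm:main}(ii) does not cover all polynomial-time algorithms. It shows that any improvement on $\kappa_*(\alpha)$ must come from a method that is sensitive to arbitrarily small noise.

\paragraph{The ground state.} Theorem~\ref{thm:existence} and~\eqref{eq:LDP} locate the satisfiability threshold only up to a constant factor in $\alpha$. We do not determine the limit of $\min_x\|\cA x\|_{\op}$, which is also asked for in~\cite{CE,Mai}.

\medskip
The remaining sections contain the deferred proofs. Section~\ref{sec:conditioning} proves Theorem~\ref{thm:SE}. Section~\ref{sec:martingale} attaches a martingale to a stable algorithm, and Section~\ref{sec:lower} uses it to prove Theorem~\ref{thm:main}(ii). Section~\ref{sec:existence} proves Theorem~\ref{thm:existence}.

\section{Proof of state evolution}\label{sec:conditioning}
\paragraph{Part (i).} We claim that, given everything computed before step $k$, the block $Q_{k-1}^\perp\bar\cA P_{k-1}^\perp$ is an isotropic Gaussian map between the corresponding subspaces. This holds for $k=1$, and we argue by induction.

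The vector $\hat e_k$ is determined by the past and lies in the range of $Q_{k-1}^\perp$. So $P_{k-1}^\perp\bar\cA^*\hat e_k$ is one row of the block. It is an isotropic Gaussian on the range of $P_{k-1}^\perp$, independent of the remaining block $Q_k^\perp\bar\cA P_{k-1}^\perp$. After scaling by $\alpha_d^{-1/2}$ and adding $P_{k-1}\tilde z^k$, it becomes a standard Gaussian vector independent of the past.

In the same way, $Q_k^\perp\bar\cA\hat v_k$ is one column of the remaining block, and is independent of $Q_k^\perp\bar\cA P_k^\perp$. Adding $Q_k\tilde W^k$ gives a Gaussian of covariance $(2/d^2)I$, independent of the past. This proves the claim and (i).

\paragraph{Part (ii).} For $j\le k$ we have $P_{j-1}\hat v_k=0$, so $\ip{\hat e_j}{\bar\cA\hat v_k}=\sqrt{\alpha_d}\,\ip{z^j}{\hat v_k}$. This gives the exact identity
\begin{equation}\label{eq:exact}
\bar\cA\hat v_k=\bar W^k+\sum_{j\le k}\Big(\sqrt{\alpha_d}\,\ip{z^j}{\hat v_k}-\ip{\hat e_j}{\tilde W^k}\Big)\hat e_j\,.
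\end{equation}
By (i), the law of large numbers and~\cite{Voi}, the Gram matrices of $(v_k(z))_k$ and of $(e_k(W)\oplus f_k)_k$ tend to $I$ in probability. The triangular matrices of Gram--Schmidt coefficients therefore tend to $I$ as well. Since $\|e_j(W)\|_{\op}=\OP$, the matrix component of $\hat e_j$ equals $e_j(W)$ up to an error $\oP$ in operator norm.

Also $\ip{z^j}{\hat v_k}\to\E[Z_jv_k(Z)]$ in probability, and $\ip{\hat e_j}{\tilde W^k}$ has law $N(0,2/d^2)$. So~\eqref{eq:exact} proves (ii) with $\hat v_k$ in place of $v_k(z)$, and it shows that $\|\cA\hat v_k\|_{\op}=\OP$. As $v_k(z)=\hat v_k+\sum_{j\le k}\oP\,\hat v_j$, part (ii) follows.

\paragraph{Part (iii).} Run the iteration on $\cA$ and on $\cA^{(\lambda)}$ with the same seed. We check that each operation preserves stability. All vectors involved have norm $\OP$, and all normalizing factors tend to $1$. So projections and Gram--Schmidt steps preserve it. Multiplication by $\bar\cA$ or $\bar\cA^*$ preserves it, because $\|\cA-\cA^{(\lambda)}\|_{2\to2}\le C_\alpha\sqrt{1-\lambda}$ with high probability. A polynomial is Lipschitz for $\|\cdot\|_2$ on tuples of matrices of operator norm at most $3$, which covers $e_k(W)$.

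Finally, approximate $v_k$ in Gaussian $L^2$ by a Lipschitz function. By (i), in each run the mean square error incurred equals the approximation error, which is arbitrarily small. So stability passes from $(z^1,\dots,z^k)$ to $v_k(z)$. \qed

\section{The martingale of a stable algorithm}\label{sec:martingale}
Given $N$, write $\cA=\Delta_1+\dots+\Delta_N$, where the $\Delta_k$ are independent copies of $\cA/\sqrt N$. Put $\cA_k=\sum_{j\le k}\Delta_j$ and $\sF_k=\sigma(\omega,\Delta_1,\dots,\Delta_k)$. The increments of $\E[x\mid\sF_k]$ may concentrate on a few directions. We remove this possibility by revealing a small amount of information at time zero. The method is an energy increment argument, similar to the conditioning used in~\cite{RT}.

\begin{proposition}\label{prop:regular}
Let $x$ be a stable algorithm and $\eps>0$. There are an integer $N$, integers $R=R_d\to\infty$ with $R\le\sqrt d$, and $\sF_N$-measurable labels $\chi\in\{1,\dots,R\}$ with the following properties. Set
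\[
\sG_k=\sF_k\vee\sigma(\chi)\,,\qquad x^k=\E[x\mid\sG_k]\,,\qquad v^k=x^k-x^{k-1}\,.
\]
\begin{enumerate}[label=(\roman*)]
\item For each $k$, we have $\E\|P(x-x^k)\|_2^2\to0$, uniformly over $\sG_k$-measurable orthogonal projections $P$ of rank at most $R^2$.
\item $\limsup_d\Prob\big(\max_{1\le k\le N}\|v^k\|_2^2>\eps\big)\le\eps$.
\end{enumerate}
\end{proposition}

By conditional Jensen, (i) gives $\E\|Pv^k\|_2^2\to0$ uniformly over $\sG_{k-1}$-measurable $P$ of rank at most $R^2$. In particular,
\begin{equation}\label{eq:rank-one}
\ip a{v^k}=\oP\qquad\text{if $a$ is $\sG_{k-1}$-measurable and }\|a\|_2=\OP\,.
\end{equation}
More generally, let $T$ be a $\sG_{k-1}$-measurable linear map, and let $P$ project onto its top $R^2$ right singular vectors. Then
\begin{equation}\label{eq:diffuse}
\|Tv^k\|_2\le\|T\|_{2\to2}\|Pv^k\|_2+\frac2R\|T\|_{\HS}\,,\qquad\|Pv^k\|_2=\oP\,.
\end{equation}
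By uniformity, this remains true when $T$ also depends on a variable independent of $\sF_N$.

\begin{proof}
\emph{Choice of $N$.} Conditionally on $\omega$, let $h$ be the part of degree at most $m$ in the Hermite expansion of $x$ as a function of $\cA$. Then
\[
\E\|x(\cA,\omega)-x(\cA^{(\lambda)},\omega)\|_2^2\ge2(1-\lambda^m)\,\E\|x-h\|_2^2\,.
\]
By stability, $\limsup_d\E\|x-h\|_2^2$ is as small as we like once $m$ is large. Let $h_k=\E[h\mid\omega,(\Delta_j)_{j\ne k}]$. Then $\E[\|h-h_k\|_2^2\mid\omega]\le1-(1-1/N)^m\le m/N$. Gaussian hypercontractivity~\cite{Jan} gives $\E\|h-h_k\|_2^4\le9^m(m/N)^2$. A union bound over $k$ shows that we can choose $m$, and then $N$, so that
\begin{equation}\label{eq:choiceN}
\limsup_d\Prob\Big(\max_k\|x-h_k\|_2>\tfrac12\sqrt\eps\Big)\le\eps\,.
\end{equation}

\emph{Proof of (i).} Define $R^{(0)}=2$ and $R^{(i+1)}=R^{(i)}\big(3(R^{(i)})^2\big)^{(R^{(i)})^2}$. Let $\Theta_i$ be the supremum of
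\[
\sum_{k=0}^N\E\big\|\E[x\mid\sF_k,\chi]\big\|_2^2
\]
over $\sF_N$-measurable labels $\chi$ with at most $R^{(i)}$ values. The sequence $\Theta_i$ is nondecreasing and bounded by $N+1$. Let $i_d\to\infty$ so slowly that $R^{(2i_d)}\le\sqrt d$. Some $i\in[i_d,2i_d)$ has $\Theta_{i+1}-\Theta_i\le(N+1)/i_d$. Take $R=R^{(i)}$, and let $\chi$ attain $\Theta_i$ up to $1/d$.

Given $P$, let $\chi'$ record the coordinates of $Px$ in a $\sG_k$-measurable orthonormal basis of the range of $P$, each to precision $R^{-2}$. Then $(\chi,\chi')$ has at most $R^{(i+1)}$ values. Refining the label increases every term of the sum above. Hence $x'=\E[x\mid\sG_k,\chi']$ satisfies
\[
\E\|x'-x^k\|_2^2\le\Theta_{i+1}-\Theta_i+1/d\longrightarrow0\,.
\]
Also, $\sG_k$ and $\chi'$ determine $Px$ to within $1/R$, so $\E\|P(x-x')\|_2^2\le R^{-2}$. This proves (i).

\emph{Proof of (ii).} We first show that $\ip{v^k}{h_k}=\oP$. Since $h_k$ does not depend on $\Delta_k$,
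\[
\Sigma_k:=\E[h_k\otimes h_k\mid\sF_{k-1}]=\E[h_k\otimes h_k\mid\sF_k]\,,\qquad\E\Tr\Sigma_k\le1\,.
\]
Let $P$ project onto the top $R^2$ eigenvectors of $\Sigma_k$. Then $\ip{Pv^k}{h_k}=\oP$ by (i). Write $v^k=v^{k,\chi}$, where each $v^{k,j}$ is $\sF_k$-measurable with norm at most $2$. Then
\[
\E\ip{v^k}{P^\perp h_k}^2\le\sum_{j\le R}\E\ip{v^{k,j}}{P^\perp\Sigma_kP^\perp v^{k,j}}\le R\cdot\frac4{R^2}\longrightarrow0\,.
\]
This proves the claim. By (i), both $\ip{v^k}{x-x^k}$ and $\ip{v^k}{x^{k-1}}$ are $\oP$. Therefore
\[
\|v^k\|_2^2=\ip{v^k}{x-h_k}+\oP\le\|v^k\|_2\,\|x-h_k\|_2+\oP\,.
\]
Together with~\eqref{eq:choiceN}, this proves (ii).
\end{proof}

\section{Proof of the lower bound}\label{sec:lower}
We use two Gaussian inequalities. The first is Talagrand's transportation inequality~\cite{Tal}, applied to the conditional law of $g$ given $\theta$. We write $I(\cdot\,;\cdot)$ for mutual information.

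\begin{lemma}\label{lem:talagrand}
Let $g$ be a centered Gaussian vector of covariance $\sigma^2I$, and let $\theta$ be any random variable. There is a copy $g'$ of $g$, independent of $\theta$, with $\E|g-g'|^2\le2\sigma^2I(g;\theta)$. It can be taken to be a function of $(g,\theta)$ and a fresh uniform variable.
\end{lemma}

The second is Gordon's comparison inequality~\cite{Gor}, in the form of~\cite[Theorem~3(i)]{TOH}.

\begin{lemma}\label{lem:gordon}
Let the matrix $\mathbf G$ and the vectors $g,h$ have independent standard Gaussian entries. For compact sets $\mathcal U,\mathcal V$, a continuous function $\phi$, and $t\in\R$,
\[
\Prob\Big(\min_{v\in\mathcal V}\max_{u\in\mathcal U}\,[u^\top\mathbf Gv+\phi(u,v)]<t\Big)
\le2\,\Prob\Big(\min_{v\in\mathcal V}\max_{u\in\mathcal U}\,[\,|v|h^\top u+|u|g^\top v+\phi(u,v)]\le t\Big)\,.
\]
\end{lemma}

\subsection{The limiting martingale}
Let $x$ be a stable algorithm. Suppose that, along a subsequence, $\Prob(\|\cA x\|_{\op}\le\kappa)\ge2\delta>0$. We must show that $\kappa_*(\alpha)\le\kappa$. Fix $0<\eps<\delta$ and apply Proposition~\ref{prop:regular}. For large $d$ the event
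\[
\mathcal E=\big\{\|\cA x\|_{\op}\le\kappa\,,\ \max_k\|v^k\|_2^2\le\eps\big\}
\]
has probability at least $\delta$.

Let $\hat\nu$ be the empirical law of $(x_i^0,\dots,x_i^N)_{i\le n}$, a probability measure on $[-1,1]^N\times\{-1,+1\}$. By compactness, the measures $\Prob(\mathcal E\cap\{\hat\nu\in\cdot\,\})$ converge weakly along a further subsequence. Fix a point $\nu$ in the support of the limit. Then
\begin{equation}\label{eq:support}
\liminf_d\Prob(\mathcal E\cap\{\hat\nu\in O\})>0\qquad\text{for every neighborhood $O$ of $\nu$}\,.
\end{equation}
Let $(\xi_0,\dots,\xi_N)$ have law $\nu$. Apply~\eqref{eq:rank-one} to entrywise continuous functions of $(x^0,\dots,x^{k-1})$. With~\eqref{eq:support}, this shows that $(\xi_k)$ is a martingale. Let $\ell_k$ be the widths of its steps, and put
\[
q_k=\E\xi_k^2\,,\qquad p_k=k/N\,,\qquad r_k=p_kq_k\,.
\]
Then $0\le q_k-q_{k-1}\le\eps$, $r_0=0$ and $r_N=q_N=1$.

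\begin{proposition}\label{prop:dual}
Let $y\in\cH_N$ be a polynomial and $m_k=\|\pi_ky\|_2^2$. Then
\begin{equation}\label{eq:dual}
\kappa\,\tau(|y|)\ge\sum_{k=1}^N\gamma_k\,,\qquad
\gamma_k:=\tau(ys_k)\sqrt{r_k-r_{k-1}}-\sqrt\alpha\,\ell_k\sqrt{p_km_k-p_{k-1}m_{k-1}}\,.
\end{equation}
\end{proposition}

\subsection{The induction argument}
We prove Proposition~\ref{prop:dual} by building a matrix version of $y$ one variable at a time. For symmetric matrices $w^1,\dots,w^N$, define
\[
\Psi_N(w)=y(\clip_3w^1,\dots,\clip_3w^N)\,,\qquad
\Psi_k(w^1,\dots,w^k)=\E\,\Psi_N(w^1,\dots,w^k,W^{k+1},\dots,W^N)\,,
\]
where the $W^j$ are independent GOE matrices. These maps are bounded in operator norm and Lipschitz for $\|\cdot\|_2$, uniformly in $d$. Evaluated at $w=(W^1,\dots,W^N)$, they satisfy, in probability,
\begin{equation}\label{eq:typical}
\begin{gathered}
\|\Psi_k\|_2^2\to m_k\,,\qquad\|\Psi_k-\Psi_{k-1}\|_2^2\to m_k-m_{k-1}\,,\\
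\ip{\Psi_k-\Psi_{k-1}}{w^k}\to\tau(ys_k)\,,\qquad\tau_d(|\Psi_N|)\to\tau(|y|)\,.
\end{gathered}
\end{equation}
Indeed, $\ip{\Psi_j}{\Psi_k}$ is a conditional expectation of $\ip{\Psi_N}{\Psi_N'}$, where the two factors are evaluated at tuples sharing exactly their first $\min(j,k)$ matrices. It tends to $m_{\min(j,k)}$ by~\cite{Voi} and bounded convergence. The third limit is obtained in the same way, and the fourth follows from convergence of moments.

Given $\eta>0$, let $\Omega_N$ be the set of tuples with $\max_k\|w^k\|_{\op}\le3$ for which every quantity in~\eqref{eq:typical} is within $\eta$ of its limit. Define recursively
\[
\Omega_{k-1}=\big\{w:\ \Prob\big((w,W^k)\in\Omega_k\big)\ge1-\eta\big\}\,.
\]
These sets are compact, and every element of $\Omega_k$ extends to an element of $\Omega_N$. For fixed $\eta$, Markov's inequality shows that $\Omega_0$ contains the empty tuple when $d$ is large. From now on let $\eta=\eta_d\to0$ so slowly that this remains true and $\eta\ge1/R$. Put
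\[
X_k=\cA_kx^k\,,\qquad M_k=\max_{w\in\Omega_k}\ip{\Psi_k(w)}{X_k}\,.
\]
Then $M_0=0$, and $M_N\le\kappa(\tau(|y|)+\eta)$ on $\mathcal E$. In view of~\eqref{eq:support}, Proposition~\ref{prop:dual} follows by summing the next lemma over $k$ and letting $\zeta\to0$. Let $\nu_k$ be the law of $(\xi_{k-1},\xi_k-\xi_{k-1})$, and let $\mathsf W_2$ be the quadratic Wasserstein distance.

\begin{lemma}\label{lem:step}
For every $\zeta>0$ there is $\zeta'>0$ such that the following holds with probability tending to one. If the empirical law of $(x_i^{k-1},v_i^k)_{i\le n}$ is within $\mathsf W_2$-distance $\zeta'$ of $\nu_k$, then $M_k\ge M_{k-1}+\gamma_k-\zeta$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\alpha$, $N$ and $y$.

\emph{Step 1: decoupling from the past.} Fix $\eta$-nets, for $\|\cdot\|_2$, of $\Omega_{k-1}$, of $[-1,1]^n$, and of a ball in $\Symm$ that contains $X_{k-1}$ with high probability. Choose a $\sG_{k-1}$-measurable triple $\theta=(w,\bar x,\bar X)$ of net points such that, with $\psi=\Psi_{k-1}(w)$,
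\[
\ip\psi{X_{k-1}}\ge M_{k-1}-\oP\,,\qquad\|\bar x-x^{k-1}\|_2\le\eta\,,\qquad\|\bar X-X_{k-1}\|_2=\oP\,.
\]
The triple takes at most $(C/\eta)^{Cn}$ values, so $I(\cA_{k-1};\theta)\le Cn\log R$. Lemma~\ref{lem:talagrand} gives a copy $\cA'$ of $\cA_{k-1}$, independent of $\theta$, with $\E\|\cA_{k-1}-\cA'\|_{\HS}^2\le C\log R$. By~\eqref{eq:diffuse},
\begin{equation}\label{eq:decouple}
\|(\cA_{k-1}-\cA')v^k\|_2=\oP\,.
\end{equation}
The pair $(\theta,\cA')$ is a function of $\chi$ and of variables that are jointly independent of $\Delta_k$. Hence $I(\Delta_k;(\theta,\cA'))\le\log R$. A second application of Lemma~\ref{lem:talagrand} gives a copy $\Delta'$ of $\Delta_k$, independent of $(\theta,\cA')$, with $\E\|\Delta_k-\Delta'\|_{\HS}^2\le4d^{-2}\log R\to0$. The three variables $\theta,\cA',\Delta'$ are independent.

\emph{Step 2: reduction to a min-max problem.} For a matrix $H$ put $u(H)=\Psi_k(w,H)-\psi$. Define the compact sets
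\begin{align*}
\mathcal U&=\big\{u(H):\ (w,H)\in\Omega_k\,,\ |\ip{u(H)}{\bar X}|\le\eta\big\}\,,\\
\mathcal V&=\big\{v\in[-2,2]^n:\ \text{the empirical law of $(\bar x_i,v_i)_{i\le n}$ is within $2\zeta'$ of $\nu_k$}\big\}\,.
\end{align*}
They depend only on $\theta$. Under the hypothesis of the lemma, $v^k\in\mathcal V$ for large $d$, so we may assume that $\mathcal V$ is nonempty.

If $H$ is a GOE matrix, then given $\theta$ the variable $\ip{u(H)}{\bar X}$ has mean zero. Its variance is $O(d^{-2})$, by the Gaussian Poincar\'e inequality. Since $w\in\Omega_{k-1}$ and $\eta d\to\infty$, it follows that
\begin{equation}\label{eq:U}
u(H)\in\mathcal U\quad\text{and}\quad\ip{u(H)}H\ge\tau(ys_k)-\eta
\end{equation}
with probability tending to one, uniformly in $\theta$.

For $u\in\mathcal U$ we have $M_k\ge\ip{\psi+u}{X_k}$, and
\[
\ip{\psi+u}{X_k}=\ip\psi{X_{k-1}}+\ip u{X_{k-1}}+\ip{\cA_{k-1}^*\psi}{v^k}+\ip u{\cA_{k-1}v^k}+\ip{\psi+u}{\Delta_kx^k}\,.
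\]
The second term is $\oP$ uniformly in $u$, by the definition of $\mathcal U$. The third is $\oP$ by~\eqref{eq:rank-one}. Applying Step 1 to the other three terms, we find that on $\{v^k\in\mathcal V\}$,
\begin{equation}\label{eq:minmax}
M_k\ge M_{k-1}+\min_{v\in\mathcal V}\max_{u\in\mathcal U}\Big[\ip u{\cA'v}+\ip{\psi+u}{\Delta'(\bar x+v)}\Big]-\oP\,.
\end{equation}

\emph{Step 3: Gaussian comparison.} Condition on $\theta$, and apply Lemma~\ref{lem:gordon} first to $\cA'$ and then to $\Delta'$. At the cost of a factor $4$ in the lower tail probability, the bracket in~\eqref{eq:minmax} may be replaced by
\[
\sqrt{p_{k-1}}\Big(\|v\|_2\ip u{H_1}+\sqrt{\alpha_d}\,\|u\|_2\ip{g_1}v\Big)
+\frac1{\sqrt N}\Big(\|\bar x+v\|_2\ip{\psi+u}{H_2}+\sqrt{\alpha_d}\,\|\psi+u\|_2\ip{g_2}{\bar x+v}\Big)\,.
\]
Here $H_1,H_2$ are GOE matrices, $g_1,g_2$ are standard Gaussian vectors, and all four are independent. The terms $\ip\psi{H_2}$ and $\ip{g_2}{\bar x}$ are $\oP$. On $\mathcal U\times\mathcal V$, up to errors $O(\zeta')+o(1)$,
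\[
\|v\|_2=\sqrt{q_k-q_{k-1}}\,,\quad\|\bar x+v\|_2=\sqrt{q_k}\,,\quad\|u\|_2=\sqrt{m_k-m_{k-1}}\,,\quad\|\psi+u\|_2=\sqrt{m_k}\,.
\]
Note that $p_{k-1}(q_k-q_{k-1})+q_k/N=r_k-r_{k-1}$, and that the analogous identity holds for $m_k$. So, uniformly and up to an error $O(\zeta')+\oP$, the comparison process equals
\[
\sqrt{r_k-r_{k-1}}\,\ip uH+\sqrt\alpha\sqrt{p_km_k-p_{k-1}m_{k-1}}\,\ip gv
\]
for a GOE matrix $H$ and a standard Gaussian vector $g$. We bound the maximum over $u$ from below by~\eqref{eq:U}.

It remains to bound $\ip gv$. The empirical law of $(\bar x_i,-g_i)$ is within $\mathsf W_2$-distance $\oP$ of the product of the empirical law of $\bar x$ with $N(0,1)$, uniformly in the fixed vector $\bar x\in[-1,1]^n$. The empirical laws of $(\bar x_i,v_i,-g_i)$ with $v\in\mathcal V$ are then precompact for $\mathsf W_2$. As $d\to\infty$ and $\zeta'\to0$, each of their limit points is one of the couplings in the definition of the width $\ell_k$. Hence, with high probability, $\min_{v\in\mathcal V}\ip gv\ge-\ell_k-o_{\zeta'}(1)$, where $o_{\zeta'}(1)\to0$ as $\zeta'\to0$.

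The min-max in~\eqref{eq:minmax} is therefore at least $\gamma_k-\zeta/2$ with high probability when $\zeta'$ is small. All estimates are uniform in $\theta$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(ii)}
Let $S=\sum_k\sqrt{r_k-r_{k-1}}\,s_k$, and consider the weakly compact convex set
\[
\mathcal Y=\Big\{Y\in\cH_N:\ \|Y\|_2^2\le\alpha\sum_j\ell_j^2\,,\quad\|Y-\pi_kY\|_2^2\le\alpha\sum_{j>k}\ell_j^2\ \text{ for }0\le k\le N\Big\}\,.
\]
The operators $T_k=p_k\pi_k-p_{k-1}\pi_{k-1}$ on $\cH_N$ are positive semidefinite and sum to the identity. For a polynomial $y$, put
\[
Y_y=-\sqrt\alpha\sum_{k=1}^N\ell_k\frac{T_ky}{\ip y{T_ky}^{1/2}}\,,
\]
omitting terms with zero denominator. By Cauchy--Schwarz, for every $h\in\cH_N$,
\[
|\ip h{Y_y}|\le\sqrt\alpha\sum_k\ell_k\ip h{T_kh}^{1/2}\,,\qquad\sum_k\ip h{T_kh}=\|h\|_2^2\,.
\]
If $\pi_jh=0$, the terms with $k\le j$ vanish. A second use of Cauchy--Schwarz shows that $Y_y\in\mathcal Y$. Since $\ip y{T_ky}=p_km_k-p_{k-1}m_{k-1}$, inequality~\eqref{eq:dual} reads
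\begin{equation}\label{eq:separation}
\tau\big(y(S+Y_y)\big)\le\kappa\,\tau(|y|)\,.
\end{equation}

We claim that $S+\mathcal Y$ meets the closed convex set $\mathcal B=\{X\in\cH_N:\|X\|\le\kappa\}$. Otherwise some $y\in\cH_N$ has
\[
\min_{Y\in\mathcal Y}\tau(y(S+Y))>\sup_{X\in\mathcal B}\tau(yX)\,.
\]
Both sides are continuous in $y$, so we may take $y$ to be a polynomial. The choice $X=\kappa\sign(y)$, with sign zero on the kernel, then contradicts~\eqref{eq:separation}.

So some $Y\in\mathcal Y$ has $\|S+Y\|\le\kappa$. Replacing $Y$ by $(Y-\Gamma(-I)Y)/2$ preserves both properties and gives $\tau(Y)=0$. Now apply $\Gamma(T)$, where $T:\R^N\to L^2[0,1]$ sends the $k$th basis vector to the normalized indicator of $(r_{k-1},r_k]$, or to $0$ if this interval is empty. We obtain $\tilde Y\in\cH$ with
\begin{equation}\label{eq:Ytilde}
\tau(\tilde Y)=0\,,\qquad\|S_1+\tilde Y\|\le\kappa\,,\qquad\|\tilde Y-\Pi_{r_k}\tilde Y\|_2^2\le\alpha\sum_{j>k}\ell_j^2\quad(0\le k\le N)\,.
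\end{equation}

It remains to construct a control, which we do on $[0,N+1]$. As functions of $B_1$, generate a copy of $\xi_0$ and an independent uniform sign $\varsigma$. Run the quantile chain of $(\xi_k)$ with $Z_k=\varsigma(B_{k+1}-B_k)$. The martingale $G_t=\E[\varsigma\xi_N\mid\mathcal F_t]$ starts at $0$, ends in $\{-1,+1\}$, and satisfies $G_{k+1}=\varsigma\xi_k$. Let $b$ be its integrand. For $1\le k\le N$,
\[
\int_k^{k+1}\E b_s\,\rmd s=\E[(\xi_k-\xi_{k-1})Z_k]=\ell_k\,.
\]
Hence, for $0\le k\le N$ and $t\in[k,k+1]$,
\[
\rho_b(t)\ge\sum_{j>k}\ell_j^2\,,\qquad q_b(t)+\eps\ge r_k\,.
\]
The second inequality is trivial for $k=0$, and otherwise follows from $q_b(t)\ge q_{k-1}\ge q_k-\eps$. By~\eqref{eq:Ytilde} and Lemma~\ref{lem:shift}, $\tilde Y^\eps$ is admissible for $b$, and $\kappa_*(\alpha)\le\kappa+2\sqrt\eps$. Letting $\eps\to0$ completes the proof. \qed

\section{Existence of signings}\label{sec:existence}
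Theorem~\ref{thm:existence} follows from the second moment method and a correlation bound valid for every symmetric convex body.

\begin{lemma}\label{lem:correlation}
Let $K\subset\R^m$ be an origin-symmetric convex body of Gaussian measure $e^{-L}$. Let $P(t)$ be the probability that two standard Gaussian vectors of correlation $t$ both lie in $K$. Then $P(t)\le P(0)\,e^{8Lt^2}$ for $|t|\le1$.
\end{lemma}
\begin{proof}
The function $P$ is even and $P(0)=e^{-2L}$. For $|t|\ge1/2$ it is enough that $P(t)\le e^{-L}$.

Let $0<t\le1/2$, let $Z$ be standard Gaussian, and put $f_t(z)=\Prob(z+\sqrt{1-t}\,Z\in K)$. Then $P(t)=\E f_t(\sqrt tZ)^2$, and It\^o's formula gives $P'(t)=\E|\nabla f_t(\sqrt tZ)|^2\ge0$. Let $\mu$ be the probability measure with density $f_t^2/P(t)$ relative to $N(0,tI)$.

The function $f_t$ is even, and it is log-concave by Pr\'ekopa's theorem. So $\nabla\log f_t$ has mean zero under $\mu$, and the potential of $\mu$ has Hessian at least $t^{-1}I$. The Brascamp--Lieb variance inequality~\cite{BL} gives
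\[
(\log P)'(t)=\E_\mu|\nabla\log f_t|^2\le t\,\E_\mu\|\nabla^2\log f_t\|_{\HS}^2=\frac t{(1-t)^2}\,\E_\mu\|\Sigma_z-I\|_{\HS}^2\,.
\]
Here $\Sigma_z$ is the covariance of $Z$ conditioned on $z+\sqrt{1-t}\,Z\in K$, and $\Sigma_z\preceq I$ by log-concavity of $f_t$. This conditional law has relative entropy $\log(1/f_t(z))$ with respect to $N(0,I)$. Since Gaussians maximize entropy at a given covariance,
\[
\log\frac1{f_t(z)}\ge\frac12\Tr(\Sigma_z-I-\log\Sigma_z)\ge\frac14\|\Sigma_z-I\|_{\HS}^2\,.
\]
By Jensen's inequality, $\E_\mu\log(1/f_t)\le\log(e^{-L}/P(t))\le L$. Thus $(\log P)'(t)\le16Lt$, and we integrate from $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Choose $\kappa'<\kappa$ with $\alpha>64\Lambda(\kappa')$, and let $\mathcal Z$ count the signings with $\|\cA x\|_{\op}\le\kappa'$. By~\eqref{eq:LDP}, the operator norm ball of radius $\kappa'$ has GOE measure $e^{-L}$ with $L\le n/32$ for large $d$. For independent uniform signings $x,x'$, Lemma~\ref{lem:correlation} gives
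\[
\frac{\E\mathcal Z^2}{(\E\mathcal Z)^2}\le\E\,e^{n\ip x{x'}^2/4}=\E\cosh\big(Z/\sqrt{2n}\big)^n\le\E\,e^{Z^2/4}=\sqrt2\,,
\]
where $Z\sim N(0,1)$. Hence $\Prob(\mathcal Z>0)\ge1/\sqrt2$. The minimum of $\|\cA x\|_{\op}$ over signings is a $\sqrt{2/d}$-Lipschitz function of the standardized Gaussian entries. By Gaussian concentration, it is at most $\kappa$ with probability tending to one.
\end{proof}

\end{document}
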